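\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sn}{\mathbb{S}^n}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nobreak\smallskip}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Linear pinching of the spectrum and the volume\\ in positive Ricci curvature}
\author{Claude}
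\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete $n$-manifold with $\Ric\geq n-1$ lies within
Gromov--Hausdorff distance $C(n)(\lambda_n-n)$ of the unit sphere. This replaces
the small exponent in a theorem of E.~Aubry by the optimal exponent $1$. More
precisely, near the sphere, this distance and the deficits of $\lambda_n$, of
$\lambda_{n+1}$, of the volume and of the radius are all comparable. For every
$n\geq4$ we also construct metrics on $\Sp^2\times\Sp^{n-2}$ with $\Ric\geq n-1$
and $\lambda_{n-1}$ arbitrarily close to $n$. Hence exactly $n$ pinched
eigenvalues are needed to recognize the sphere topologically, which answers a
question of Aubry.

\medskip
Pour les vari\'et\'es compl\`etes telles que $\Ric\geq n-1$, nous majorons la
distance de Gromov--Hausdorff \`a $\sn$ par $C(n)(\lambda_n-n)$, avec
l'exposant optimal. Pr\`es de la sph\`ere, cette distance est comparable aux
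d\'efauts de $\lambda_n$, de $\lambda_{n+1}$, du volume et du rayon. Pour
$n\geq4$, des m\'etriques sur $\Sp^2\times\Sp^{n-2}$ montrent que le pincement
de $\lambda_{n-1}$ ne d\'etermine pas la topologie.
\end{abstract}

\section{Introduction}

{\bf Standing assumption: $(M,g)$ is connected and complete, has dimension
$n\geq2$, and satisfies $\Ric\geq n-1$.} Such a manifold is compact. We write
$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of
$-\Delta$, repeated according to multiplicity, $\Rad M=\min_x\max_y d(x,y)$ for
the radius, and $d_{GH}$ for the Gromov--Hausdorff distance. By the theorems of
Lichnerowicz, Bishop and Myers, the five \emph{deficits}
\begin{equation}\label{deficits}
\begin{gathered}
\min(1,\lambda_n-n),\qquad \min(1,\lambda_{n+1}-n),\\
\Vol\sn-\Vol M,\qquad \pi-\Rad M,\qquad d_{GH}(M,\sn)
\end{gathered}
\end{equation}
are nonnegative. Each of them vanishes only when $M$ is the unit sphere $\sn$.

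The stability of this characterization was established by T.~Colding
\cite{Co1,Co2} for the last three deficits, by P.~Petersen \cite{Pe} for
$\lambda_{n+1}$, and by E.~Aubry \cite{Au} for $\lambda_n$ (see also
\cite{Ber,Ho}). The differentiable conclusion is due to J.~Cheeger and
T.~Colding \cite{CC}.

\begin{theo}[\cite{Co1,Co2,Pe,Au,CC}]\label{known}
For every $\eta>0$ there is $\delta(n,\eta)>0$ such that, if one of the
deficits \eqref{deficits} is less than $\delta(n,\eta)$, then all of them are
less than $\eta$ and $M$ is diffeomorphic to $\sn$.
\end{theo}

The main theorem of \cite{Au} comes with a rate:
$d_{GH}(M,\sn)\leq C(n)(\lambda_n-n)^{\beta(n)}$ for some $\beta(n)>0$. It is
obtained by combining
\[
\lambda_{n+1}-n\leq C(n)(\lambda_n-n)^{\frac12}
\quad\text{and}\quad
d_{GH}(M,\sn)\leq C(n)(\lambda_{n+1}-n)^{\frac1{384(n+1)^3}} .
\]
The second inequality is proved by means of Petersen's map $\Phi:M\to\sn$,
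whose components are the first $n+1$ nonconstant eigenfunctions, normalized to
take values in the sphere. B.~Wang and X.~Zhao \cite{WZ} later showed that, for
$n\geq3$, $\Phi$ is a bi-H\"older diffeomorphism, and that it is not uniformly
bi-Lipschitz. The other rates we know for the distance to the model also involve a
dimension-dependent power; see \cite{Ai}, \cite[Lemma 2.5]{WZ} and
\cite[Corollary 1.2]{KP}. Our first result determines the true rate.

\begin{main}\label{A}
There is a constant $C(n)$ such that each of the five deficits
\eqref{deficits} is at most $C(n)$ times any other. In particular,
\[
C(n)^{-1}\min(1,\lambda_n-n)\ \leq\ d_{GH}(M,\sn)\ \leq\ C(n)\,(\lambda_n-n).
\]
Moreover, there is $\e(n)>0$ such that, if $\lambda_n\leq n+\e(n)$, then $M$ is
diffeomorphic to $\sn$, the map $\Phi$ is onto, and
\[
\bigl|d_{\sn}(\Phi(x),\Phi(x'))-d(x,x')\bigr|\leq C(n)(\lambda_n-n)
\qquad\text{for all }x,x'\in M .
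\]
\end{main}

\begin{remark}
Since the estimate is two-sided, the exponent $1$ is attained along every
sequence converging to $\sn$. Theorem~\ref{A} also gives the optimal form
$d_{GH}(M,\sn)\leq C(n)(\Vol\sn-\Vol M)$ of Colding's volume theorem.
J.~Kim and J.~Park \cite{KP} recently bounded the volume deficit linearly by an
integral gap attached to the Green function. Their Gromov--Hausdorff estimate,
deduced from \cite{Au}, therefore holds with exponent $1$ as well.
\end{remark}

Since $\Phi$ is equivariant, the volume pinching theorems of \cite{Au} for
non-simply connected manifolds improve in the same way.

\begin{main}\label{B}
There are constants $\e(n)>0$ and $C(n)$ with the following property. Suppose that
\[
\eta:=1-\frac{\#\pi_1(M)\,\Vol M}{\Vol\sn}\leq\e(n).
\]
Then, for some free orthogonal action of $\pi_1(M)$ on $\sn$, we have
$d_{GH}\bigl(M,\sn/\pi_1(M)\bigr)\leq C(n)\,\eta$.
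\end{main}

It remains to discuss the number of eigenvalues. Aubry constructed metrics on
$\sn$ with $\lambda_{n-1}\to n$ that stay far from the round metric. He left
open the problem of finding the least $k$ for which $\lambda_k\leq n+\e(n)$
forces $M$ to be diffeomorphic to $\sn$, and in particular whether $k=n-1$
suffices \cite[\S1 and \S7]{Au}. The examples of M.~Anderson \cite{An} and
Y.~Otsu \cite{Ot} exclude $k=1$ when $n\geq4$. We show that every $k<n$ is
excluded.

\begin{main}\label{C}
For every $n\geq4$ and every $\e>0$, there is a smooth metric on
$\Sp^2\times\Sp^{n-2}$ with $\Ric\geq n-1$ and $\lambda_{n-1}\leq n+\e$.
Consequently, for $n\geq4$, the least $k$ above is $k=n$, even if one only asks
for the homotopy type of $\sn$.
\end{main}

\noindent{\sc Plan of the article.}
Section~\ref{s2} gives linear bounds on the eigenfunctions. They show that
$\Phi$ increases distances by at most $C(n)(\lambda_{n+1}-n)$. The difficulty
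is to prove that it does not decrease them by more. The usual route, through an
$L^2$ bound on the Hessian and the segment inequality, loses a square root and
then a dimensional power. In Section~\ref{s3} we instead regard a harmonic map
with Jacobian close to $1$ as an approximate solution of a linear system, and we
test this system against two explicit tensor fields. The second one controls the
metric, in the direction of the axis, on a tube whose radius is as small as the
error. Section~\ref{s4} applies this to the cone over $M$.
Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s5}, and
Theorem~\ref{C} in Section~\ref{s6}.

\section{Eigenfunctions with eigenvalue close to $n$}\label{s2}

The letter $C$ denotes positive constants depending only on $n$, which may change
from line to line. The threshold $\e(n)$ will be decreased finitely many times.
We write $\fint$ for the average over $M$, and $\omega_N$ for the volume of the
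unit ball of $\R^N$.

In this section $\lambda_{n+1}\leq n+\e$, with $0<\e\leq\e(n)$. Choose
$f_1,\dots,f_{n+1}$ with $\Delta f_i=-\lambda_if_i$ and
$\fint f_if_j=\delta_{ij}/(n+1)$, and set
\[
F=(f_1,\dots,f_{n+1}),\qquad \Phi=F/|F| .
\]
Besides Theorem~\ref{known}, we use the following two facts from \cite{Au}.
The second is needed only for Theorem~\ref{B}.

\begin{proposition}[{\cite[\S3 and \S4]{Au}}]\label{aubry}
Suppose that $\lambda_{n+1}\leq n+\e(n)$.
\begin{itemize}
\item[(i)] $M$ is orientable, $F$ does not vanish, and $\Phi:M\to\sn$ has degree
$\pm1$.
\item[(ii)] If a finite group acts freely and isometrically on $M$, then it has a
free orthogonal action on $\sn$ for which $\Phi$ is equivariant.
\end{itemize}
\end{proposition}

\step{Two mean value inequalities.}
The heat kernel bound of Li and Yau \cite{LY}, the Bishop--Gromov inequality and
$\Diam M\leq\pi$ give $\|e^{\Delta}\phi\|_\infty\leq C\fint|\phi|$. We deduce two
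standard estimates, for smooth $\phi$ and a constant $b\geq0$:
\begin{align}
\phi\geq0,\ \ \Delta\phi\geq-b\phi\quad&\Longrightarrow\quad
\phi\leq Ce^b\fint\phi,\label{mv1}\\
\Delta\phi\geq-b\quad&\Longrightarrow\quad \phi\leq\fint\phi+Cb.\label{mv2}
\end{align}
In the first case, $\phi\leq e^be^{\Delta}\phi$. In the second case, $\Delta\phi$
has mean zero and $\fint|\Delta\phi|\leq2b$. As $\lambda_1\geq n$, we get
$\|e^{t\Delta}\Delta\phi\|_\infty\leq Cbe^{-nt}$ for $t\geq2$. We also have
$e^{t\Delta}\Delta\phi\geq-b$ for all $t$. It remains to write
$\phi-\fint\phi=-\int_0^\infty e^{t\Delta}\Delta\phi\,dt$.

\step{The Gram matrix.}
The next two lemmas are linear versions of estimates of \cite{Pe} and
\cite[\S2, \S3]{Au}.

\begin{lemma}\label{gram}
For $k\leq n+1$ there is a number $a_k\geq1$, with
$a_k^2\leq1+C(\lambda_k-n)$, such that
\[
\bigl(f_if_j+\langle\nabla f_i,\nabla f_j\rangle\bigr)_{i,j\leq k}\leq a_k^2\,I
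\]
at every point, in the sense of symmetric matrices.
\end{lemma}

\begin{proof}
For $\xi\in\R^k$ put $f_\xi=\sum\xi_if_i$ and $Q_\xi=f_\xi^2+|\nabla f_\xi|^2$.
Let $a_k^2$ be the maximum of $Q_\xi(x)$ over $x\in M$ and $|\xi|=1$. For
$|\xi|=1$ we have $1\leq\fint Q_\xi\leq1+(\lambda_k-n)$. Moreover
$\Delta f_\xi=-nf_\xi-f_\zeta$, where $\zeta_i=(\lambda_i-n)\xi_i$. Bochner's
formula and $|\nabla^2f_\xi|^2\geq(\Delta f_\xi)^2/n$ give
\[
\tfrac12\Delta Q_\xi\geq f_\xi f_\zeta-\langle\nabla f_\xi,\nabla f_\zeta\rangle
\geq-\sqrt{Q_\xi Q_\zeta}\geq-(\lambda_k-n)a_k^2 .
\]
By \eqref{mv2}, $a_k^2\leq1+(\lambda_k-n)+C(\lambda_k-n)a_k^2$. The last term
can be absorbed when $\e(n)$ is small.
\end{proof}

\begin{lemma}\label{lip}
We have $\bigl||F|-1\bigr|\leq C\e$, and $\Phi$ is $(1+C\e)$-Lipschitz.
\end{lemma}

\begin{proof}
Let $a=a_{n+1}$. By Lemma~\ref{gram}, the function $w=a^2-|F|^2$ is nonnegative,
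$F$ is $a$-Lipschitz, and $\sum|\nabla f_i|^2\leq(n+1)a^2-|F|^2$. Hence
\[
\Delta w=-2\sum|\nabla f_i|^2+2\sum\lambda_if_i^2\geq-2(n+1)w .
\]
Since $\fint w=a^2-1\leq C\e$, inequality \eqref{mv1} gives $w\leq C\e$. Both
assertions follow.
\end{proof}

As $\Phi$ is onto, we may assume from now on that $\Vol M\geq\frac34\Vol\sn$.

\section{Harmonic maps with Jacobian close to $1$}\label{s3}

Put $N=n+1\geq3$, and let $B(z,r)$ denote the open balls of $\R^N$. In this
section $\Omega$ is an oriented Riemannian $N$-manifold without boundary, not
necessarily complete or connected. We consider a map
$u=(u_1,\dots,u_N):\Omega\to B(0,5)$, with signed Jacobian $J=\det du$, under
the following hypotheses.
\begin{itemize}
\item[(H1)] $\Ric_\Omega\geq0$, and the Nash inequality
$\|\phi\|_2^{2+4/N}\leq S\,\|\nabla\phi\|_2^2\,\|\phi\|_1^{4/N}$ holds for all
$\phi\in C_c^\infty(\Omega)$.
\item[(H2)] $u$ is harmonic, proper and of degree $1$, and $|du(v)|\leq|v|$ for
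all $v\in T\Omega$.
\item[(H3)] $\int_\Omega(1-J)\leq\delta$.
\end{itemize}
Constants may here depend on $S$ as well as on $n$. We set
$\Omega(z,r)=u^{-1}(B(z,r))$.

\begin{proposition}\label{local}
There is $\delta(n,S)>0$ such that, if $0<\delta\leq\delta(n,S)$, then:
\begin{itemize}
\item[(i)] $\Vol\Omega(z,r)\leq(1+C\sqrt\delta\,)\,\omega_Nr^N$ whenever
$|z|\leq3$ and $\delta\leq r\leq1$;
\item[(ii)] if $|z|\leq1$, there is a curve in $\Omega$ of length at most
$|z|+C\delta$ whose ends $Z,Z'$ satisfy $|u(Z)|\leq2\delta$ and
$|u(Z')-z|\leq2\delta$.
\end{itemize}
\end{proposition}

\begin{remark}
The use of harmonic maps, of Bochner's formula and of the degree to compare a
manifold with $\R^N$ goes back to Colding \cite{Co3} and Cheeger--Colding.
The behaviour of such maps at small scales is the subject of the transformation
theorems, see \cite{CJN}. The closest result to Lemma~\ref{morrey} below is
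\cite[Theorem 3.1]{AS}, where G.~Antonelli and G.~Sz\'ekelyhidi show that
top-dimensional splitting maps persist at smaller scales with an arbitrarily
small power loss. We give a direct proof of the version we need. Such estimates
on balls do not by themselves give (ii), because of that loss. It is removed by
Lemma~\ref{tube}.
\end{remark}

Functions defined on $\R^N$ are understood to be composed with $u$ when they are
integrated over $\Omega$. We write $D$, $\dv$ and $\Delta_0$ for the Euclidean
differential, divergence and Laplacian, and $\langle\cdot,\cdot\rangle$ for the
Hilbert--Schmidt product of matrices. The degree assumption means that
\begin{equation}\label{degree}
\int_\Omega\phi\,J=\int_{\R^N}\phi(x)\,dx
\end{equation}
for every bounded Borel function $\phi$ with compact support in $B(0,5)$.

\step{The linearized system.}
Set
\[
V=I-\bigl(\langle\nabla u_i,\nabla u_j\rangle\bigr)_{i,j\leq N},\qquad q=1-J .
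\]
By (H2), $0\leq V\leq I$ and $0\leq q\leq2$. We claim that
\begin{equation}\label{algebra}
|V|\leq Cq,\qquad \bigl|q-\tfrac12\tr V\bigr|\leq Cq^2 .
\end{equation}
If $v$ is the largest eigenvalue of $V$, then
$J\leq\sqrt{\det(I-V)}\leq1-v/2$. This gives the first inequality. Where
$J\geq0$, the second follows from
$\sqrt{\det(I-V)}=1-\frac12\tr V+O(|V|^2)$, which holds uniformly for
$0\leq V\leq I$. Where $J<0$ it is trivial, since $q>1$.

Bochner's formula, applied to $u_\xi=\sum\xi_iu_i$ for $\xi\in\R^N$, gives
\begin{equation}\label{bochner}
\sum_{i,j}\xi_i\xi_j\,\Delta V_{ij}\leq-2|\nabla^2u_\xi|^2 .
\end{equation}
Thus the matrix $\Delta V$ is nonpositive. For a field $\Psi$ of symmetric
matrices and a vector field $Y$ on $\R^N$, define
\[
L(\Psi,Y)=\Delta_0\Psi+DY-\tfrac12(\dv Y)\,I .
\]

\begin{lemma}\label{linear}
If $\Psi$ and $Y$ are smooth and compactly supported in $B(0,5)$, and if
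$\Psi\geq0$, then
\[
\int_\Omega\langle V,L(\Psi,Y)\rangle\leq
C\int_\Omega q^2\bigl(|D^2\Psi|+|DY|\bigr).
\]
\end{lemma}

\begin{proof}
Since $u$ is proper, integrations by parts produce no boundary terms. By
\eqref{bochner},
\[
\int\langle V,\Delta(\Psi\circ u)\rangle=\int\langle\Delta V,\Psi\rangle\leq0 .
\]
Since $u$ is harmonic,
$\Delta(\Psi\circ u)=\Delta_0\Psi-\sum V_{kl}\,\partial_k\partial_l\Psi$.
With \eqref{algebra}, this gives
$\int\langle V,\Delta_0\Psi\rangle\leq C\int q^2|D^2\Psi|$.

Next,
$0=\sum_i\int\langle\nabla u_i,\nabla(Y_i\circ u)\rangle=\int\langle I-V,DY\rangle$,
and $\int J\dv Y=0$ by \eqref{degree}. Therefore
$\int\langle V,DY\rangle=\int q\dv Y$, and
\[
\int\bigl\langle V,DY-\tfrac12(\dv Y)I\bigr\rangle
=\int\bigl(q-\tfrac12\tr V\bigr)\dv Y\leq C\int q^2|DY| .\qedhere
\]
\end{proof}

\step{The error term is superlinear.}
Fix the exponents
\[
\gamma=\frac2{N+2},\qquad \alpha=\frac{\gamma}{1+\gamma}=\frac2{N+4}<\frac12 .
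\]

\begin{lemma}\label{nash}
For $|z|\leq3$ and $0<r\leq1$,
\[
r^{-N}\int_{\Omega(z,r)}q^2\leq
C\Bigl(r^{-N}\int_{\Omega(z,2r)}q\Bigr)^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Let $m=\int_{\Omega(z,2r)}q$. Choose $\chi\in C_c^\infty(B(z,2r))$ with
$0\leq\chi\leq1$, equal to $1$ on $B(z,r)$, and with
$r|D\chi|+r^2|D^2\chi|\leq C$. By \eqref{bochner} and \eqref{algebra},
\[
2\int\chi^2\sum_i|\nabla^2u_i|^2\leq-\int\tr V\,\Delta(\chi^2\circ u)\leq Cr^{-2}m .
\]
We have $|\nabla q|\leq C\sum|\nabla^2u_i|$ and $q^2\leq2q$. So the function
$\phi=(\chi\circ u)\,q$ satisfies $\|\nabla\phi\|_2^2\leq Cr^{-2}m$ and
$\|\phi\|_1\leq m$. By (H1),
\[
\Bigl(\int_{\Omega(z,r)}q^2\Bigr)^{\frac{N+2}N}\leq Cr^{-2}m^{\frac{N+4}N}
=Cr^{N+2}\bigl(r^{-N}m\bigr)^{\frac{N+4}N}.
\]
Raise both sides to the power $N/(N+2)$.
\end{proof}

\step{Estimate on balls.}

\begin{lemma}\label{morrey}
If $\delta\leq\delta(n,S)$, $|z|\leq3$ and $\delta\leq r\leq1$, then
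\[
\int_{\Omega(z,r)}q\leq C\delta\,r^{N-\alpha},\qquad
\int_{\Omega(z,r)}q^2\leq C\delta\,r^N(\delta/r)^\gamma .
\]
\end{lemma}

\begin{proof}
We use coordinates $x$ on $\R^N$ centred at $z$. For $0<\rho\leq1$, put
\[
R=(|x|^2+\rho^2)^{1/2},\qquad w=R^{\alpha-N},\qquad m(\rho)=\int_\Omega q\,w .
\]
Let $E=\sum x_i\partial_i$, and consider the smooth positive radial function
\[
\psi(x)=\int_0^1w(tx)\,t^{N-1}\log(1/t)\,dt .
\]
Since $t^2|x|^2+\rho^2\geq t^2R^2$ and $\alpha>0$, we have
$|D^j\psi|\leq CR^{\alpha-N-j}$ for $j\leq2$. On the function $t^Nw(tx)$, the
operator $E+N$ acts as $t\partial_t$. An integration by parts in $t$ therefore gives
$(E+N)^2\psi=w$.

Set $h=(E+N+2)\psi$, and take
\[
\Psi=\psi\,x\otimes x\geq0,\qquad Y=-h\,x .
\]
Then $|D^2\Psi|+|DY|\leq Cw$. As $\psi$ is radial,
\[
\Delta_0\Psi=2\psi I+(Eh)\frac{x\otimes x}{|x|^2},\qquad
DY=-hI-(Eh)\frac{x\otimes x}{|x|^2},\qquad \dv Y=-(E+N)h .
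\]
It follows that
\[
L(\Psi,Y)=\Bigl(2\psi+\tfrac12(E+N-2)(E+N+2)\psi\Bigr)I
=\tfrac12\bigl((E+N)^2\psi\bigr)I=\tfrac12\,w\,I .
\]
Apply Lemma~\ref{linear} to $(\chi\Psi,\chi Y)$, where $\chi$ is a fixed cut-off
equal to $1$ on $\{|x|\leq\frac12\}$ and supported in $\{|x|<1\}$. On
$\{|x|\geq\frac12\}$, the weight $w$ and all the terms containing a derivative of
$\chi$ are bounded by $C$. Using \eqref{algebra} and (H3), we obtain
\begin{equation}\label{weighted}
m(\rho)\leq C\delta+C\int_{\Omega(z,1)}q^2w .
\end{equation}

Now let $\rho$ be a power of $1/2$. By the definition of $m(\rho)$,
\begin{equation}\label{ball}
r^{-N}\int_{\Omega(z,2r)}q\leq Cr^{-\alpha}m(\rho)\qquad\text{for }\rho\leq r\leq1 .
\end{equation}
Split $B(z,1)$ into $B(z,\rho)$ and dyadic annuli, and use Lemma~\ref{nash}. With
$r$ running over $\rho,2\rho,\dots,1$, we find
\[
\int_{\Omega(z,1)}q^2w\leq C\sum_r r^{\alpha-N}\int_{\Omega(z,r)}q^2
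\leq C\sum_r r^\alpha\bigl(r^{-\alpha}m(\rho)\bigr)^{1+\gamma}
\leq C\,m(\rho)\bigl(\rho^{-\alpha}m(\rho)\bigr)^\gamma .
\]
So \eqref{weighted} becomes, for a fixed constant $C_1\geq1$,
\begin{equation}\label{boot}
m(\rho)\leq C_1\delta+C_1\bigl(\rho^{-\alpha}m(\rho)\bigr)^\gamma m(\rho).
\end{equation}

We show by induction that $m(\rho)\leq2C_1\delta$ for all dyadic
$\rho\in[\delta/2,1]$. First, $m(1)\leq\delta$. If the bound holds for $2\rho$,
then $m(\rho)\leq2^Nm(2\rho)\leq2^{N+1}C_1\delta$. Hence
$\rho^{-\alpha}m(\rho)\leq C\delta^{1-\alpha}$. For $\delta(n,S)$ small, the last
term of \eqref{boot} is then at most $m(\rho)/2$, which closes the induction.

Finally, take $\rho\in[\delta/2,\delta)$ in \eqref{ball}. This gives the first
inequality of the lemma. The second follows from \eqref{ball} and
Lemma~\ref{nash}, because $\alpha(1+\gamma)=\gamma$.
\end{proof}

By \eqref{degree}, $\Vol\Omega(z,r)=\omega_Nr^N+\int_{\Omega(z,r)}q$. Since
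$\delta r^{-\alpha}\leq\sqrt\delta$ for $r\geq\delta$, part (i) of
Proposition~\ref{local} is proved.

\step{Estimate on tubes.}
The hypotheses are invariant under rotations of $\R^N$. To prove (ii), we may
therefore assume that $z=\ell e_N$. The case $\ell=0$ is trivial because $u$ is
onto, so let $0<\ell\leq1$. Write points of $\R^N$ as $(y,t)\in\R^n\times\R$,
and let
\[
T=\{|y|<\delta\}\times[0,\ell].
\]

\begin{lemma}\label{tube}
$\displaystyle\int_{u^{-1}(T)}\bigl(V_{NN}+q^2\bigr)\leq C\delta^{n+1}$.
\end{lemma}

\begin{proof}
This time put $R=(|y|^2+\delta^2)^{1/2}$. For $\delta\leq r\leq1$, the set
$B(0,3)\cap\{|y|\leq r\}$ is covered by $C/r$ balls of radius $r$ centred in
$B(0,3)$. By Lemma~\ref{morrey}, the integrals of $q$ and $q^2$ over its preimage
are at most $C\delta r^{n-\alpha}$ and $C\delta r^n(\delta/r)^\gamma$
respectively. We sum over $r=\delta,2\delta,4\delta,\dots$ up to $1$, and use
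(H3) on $\{|y|\geq\frac12\}$. This gives
\begin{equation}\label{sums}
\int_{\Omega(0,3)}q\,R^{1-n}+\int_{\Omega(0,3)}q^2R^{-n}
\leq C\delta\Bigl(1+\sum_r r^{1-\alpha}+\sum_r(\delta/r)^\gamma\Bigr)\leq C\delta .
\end{equation}

Identify $y$ with $(y,0)$, and let $\Pi=I-e_N\otimes e_N$. Take
\[
\Psi=R^{-n}\Bigl(y\otimes y+\frac{\delta^2}2\,I\Bigr)\geq0,\qquad
Y=-\bigl(2R^{-n}+n\delta^2R^{-n-2}\bigr)\,y .
\]
With $k=2nR^{-n-2}+n(n+2)\delta^2R^{-n-4}$, direct differentiation gives
\begin{align*}
\Delta_0R^{-n}&=2nR^{-n-2}-n(n+2)\delta^2R^{-n-4},\\
\Delta_0(R^{-n}y\otimes y)&=2R^{-n}\,\Pi-k\,y\otimes y,\\
DY&=-\bigl(2R^{-n}+n\delta^2R^{-n-2}\bigr)\Pi+k\,y\otimes y,\\
\dv Y&=-n(n+2)\delta^4R^{-n-4}.
\end{align*}
Adding these up, we find
\begin{equation}\label{identity}
L(\Psi,Y)=n\delta^2R^{-n-2}(I-\Pi)=n\delta^2R^{-n-2}\,e_N\otimes e_N .
\end{equation}

Let $\chi\geq0$ be a fixed cut-off equal to $1$ on $B(0,2)$ and supported in
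$B(0,3)$. We have $|D^j\Psi|\leq CR^{2-n-j}$ and $|D^jY|\leq CR^{1-n-j}$ for
$j\leq2$, and $R\leq4$ on $B(0,3)$. Hence
\[
|L(\chi\Psi,\chi Y)-\chi L(\Psi,Y)|\leq CR^{1-n},\qquad
|D^2(\chi\Psi)|+|D(\chi Y)|\leq CR^{-n}.
\]
Lemma~\ref{linear}, together with \eqref{algebra}, \eqref{sums} and
\eqref{identity}, yields
\[
\int_\Omega\chi\,\delta^2R^{-n-2}\,V_{NN}\leq C\delta .
\]
The integrand is nonnegative, and on $T$ we have $\chi=1$ and
$R\leq\sqrt2\,\delta$. This proves the bound on $V_{NN}$. The bound on $q^2$ is
contained in \eqref{sums}.
\end{proof}

\step{Lifting a segment.}
Let $u'=(u_1,\dots,u_n)$, and let $V'$ be the upper left $n\times n$ block of $V$.
By \eqref{algebra}, the coarea factor of $u'$ satisfies
\[
\sqrt{\det(I-V')}\leq1-\tfrac12\tr V+\tfrac12V_{NN}+Cq^2
\leq J+\tfrac12V_{NN}+Cq^2 .
\]
We integrate over $u^{-1}(T)$. The coarea formula, \eqref{degree} and
Lemma~\ref{tube} give
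\[
\int_{|y|<\delta}\mathcal H^1\bigl(u^{-1}(\{y\}\times[0,\ell])\bigr)\,dy
\leq\omega_n\delta^n\ell+C\delta^{n+1}.
\]
By Sard's theorem, there is thus a regular value $y$ of $u'$, with $|y|<\delta$,
such that $u^{-1}(\{y\}\times[0,\ell])$ has length at most $\ell+C\delta$.

Choose regular values $t_1<t_2$ of the restriction of $u_N$ to the
$1$-manifold $u'^{-1}(y)$, lying in $(0,\ell)$, with $t_1<\delta$ and
$t_2>\ell-\delta$. Then $u^{-1}(\{y\}\times[t_1,t_2])$ is a compact $1$-manifold
with boundary $u^{-1}(y,t_1)\cup u^{-1}(y,t_2)$. Each $(y,t_i)$ is a regular
value of a map of degree $1$, so it has an odd number of preimages. Some component is
therefore an arc joining $u^{-1}(y,t_1)$ to $u^{-1}(y,t_2)$. This arc satisfies
(ii), and Proposition~\ref{local} is proved.\qed

\section{Distortion of $\Phi$}\label{s4}

We return to the setting of Section~\ref{s2}, and prove the following.

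\begin{proposition}\label{distortion}
If $\lambda_{n+1}\leq n+\e$ with $0<\e\leq\e(n)$, then for all $x,x'\in M$,
\[
\bigl|d_{\sn}(\Phi(x),\Phi(x'))-d(x,x')\bigr|\leq C\e .
\]
\end{proposition}

By Lemma~\ref{lip}, it is enough to bound $d(x,x')$ from above.

\step{A harmonic map on the cone.}
Let $X=(0,\infty)\times M$, with the metric $d\tau^2+\tau^2g$. It has dimension
$N=n+1$ and nonnegative Ricci curvature. Since $\Diam M\leq\pi$,
\begin{equation}\label{cone}
d_X\bigl((\tau,x),(\tau',x')\bigr)^2=\tau^2+\tau'^2-2\tau\tau'\cos d(x,x').
\end{equation}
Define $\beta_i\in[1,1+\e]$ by $\beta_i(\beta_i+n-1)=\lambda_i$. The functions
$U_i=\tau^{\beta_i}f_i$ are harmonic on $X$, and
\[
\langle\nabla U_i,\nabla U_j\rangle
=\tau^{\beta_i+\beta_j-2}\bigl(\beta_i\beta_jf_if_j+\langle\nabla f_i,\nabla f_j\rangle_g\bigr).
\]
Let $\mathcal A=(1,20)\times M$. By Lemmas~\ref{gram} and~\ref{lip}, for a
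suitable $C$, the harmonic map $u=(1+C\e)^{-1}(U_1,\dots,U_N)$ satisfies on
$\overline{\mathcal A}$
\begin{equation}\label{close}
|du(v)|\leq|v|,\qquad |u(\tau,x)-\tau\Phi(x)|\leq C\e .
\end{equation}

\step{The hypotheses of Section~\ref{s3} hold.}
By Proposition~\ref{aubry}(i), we can orient $\mathcal A$ so that
$(\tau,x)\mapsto\tau\Phi(x)$ has degree $1$. Consider the linear homotopy between this map and
$u$. By \eqref{close}, it keeps the image of $\partial\mathcal A$ away from the
shell $\{2\leq|z|\leq19\}$. So $u|_{\mathcal A}$ is proper and of degree $1$ over
the interior of this shell.

Let $\phi:\R^N\to[0,1]$ be radial and $1$-Lipschitz, equal to $1$ on
$\{4\leq|z|\leq16\}$ and to $0$ outside $\{3\leq|z|\leq17\}$. Using
\eqref{close} and $\Vol M\leq\Vol\sn$, we get
\[
\int_{\mathcal A}(\phi\circ u)(1-J)=\int_{\mathcal A}\phi\circ u-\int_{\R^N}\phi
\leq\Bigl(\frac{\Vol M}{\Vol\sn}-1\Bigr)\int_{\R^N}\phi+C\e\leq C\e .
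\]
Fix $x\in M$, and put
\[
P=(10,x),\qquad z_0=u(P),\qquad \Omega=\mathcal A\cap u^{-1}(B(z_0,5)).
\]
Since $\phi=1$ on $B(z_0,5)$, the map $u-z_0$ satisfies (H2) and (H3) on
$\Omega$, with $\delta=C\e$.

For (H1) we use the following Sobolev inequality \cite[Theorem 3.1]{SC}. If $B$
is a ball of radius $r$ in a complete $N$-manifold with $\Ric\geq0$ and $N\geq3$,
then
\[
\|\phi\|_{\frac{2N}{N-2}}^2\leq C(N)(\Vol B)^{-2/N}\int\bigl(r^2|\nabla\phi|^2+\phi^2\bigr)
\qquad\text{for }\phi\in C_c^\infty(B).
\]
We apply it in the product $\R\times M$, to a ball of radius $30$ containing
$\mathcal A$. Recall that $\Vol M\geq\frac34\Vol\sn$. On $\mathcal A$, the
product and cone metrics are $20$-bi-Lipschitz, and
$\|\phi\|_2\leq C\|\partial_\tau\phi\|_2$ for $\phi\in C_c^\infty(\mathcal A)$.
Hence $\|\phi\|_{2N/(N-2)}\leq C\|\nabla\phi\|_2$ for the cone metric.
H\"older's inequality now gives (H1), with $S=S(n)$.

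\step{Points with close images are close.}

\begin{lemma}\label{fibre}
If $Z_1,Z_2\in\Omega$ satisfy $|u(Z_1)-z_0|\leq1$ and
$|u(Z_1)-u(Z_2)|\leq2\delta$, then $d_X(Z_1,Z_2)\leq C\delta$.
\end{lemma}

\begin{proof}
Fix $K=K(n)$ with $(1+2/K)^N\leq5/4$. For $\e(n)$ small, the balls $B_1,B_2$ of $X$
with centres $Z_1,Z_2$ and radius $K\delta$ lie in $\mathcal A$. By
\eqref{close}, $u$ maps them into $B(u(Z_1),(K+2)\delta)$. So
Proposition~\ref{local}(i) gives
\[
\Vol(B_1\cup B_2)\leq\tfrac54\bigl(1+C\sqrt\delta\,\bigr)\omega_N(K\delta)^N
<\tfrac32\,\omega_N(K\delta)^N .
\]
By \eqref{cone}, the slices $\{\tau=\text{const}\}$ of $B_i$ are balls of $M$,
with the same radii as in the cone over $\sn$. The Bishop--Gromov inequality on
$M$ therefore gives
\[
\Vol B_i\geq\frac{\Vol M}{\Vol\sn}\,\omega_N(K\delta)^N\geq\tfrac34\,\omega_N(K\delta)^N .
\]
Hence $B_1$ and $B_2$ meet.
\end{proof}

\step{End of the proof of Proposition~\ref{distortion}.}
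Let $\theta=d_{\sn}(\Phi(x),\Phi(x'))$, and suppose first that $\theta\leq1/20$.
Put $P'=(10,x')$. By \eqref{close},
\[
|u(P')-z_0|\leq20\sin(\theta/2)+C\e\leq1 .
\]
Proposition~\ref{local}(ii) provides a curve of length at most
$|u(P')-z_0|+C\delta$. By Lemma~\ref{fibre}, its ends are within $C\delta$ of $P$
and $P'$ respectively. Thus
\[
20\sin\bigl(d(x,x')/2\bigr)=d_X(P,P')\leq20\sin(\theta/2)+C\e .
\]
Since $d(x,x')\leq\pi$ and $\arcsin$ is Lipschitz on $[0,\frac12]$, we conclude
that $d(x,x')\leq\theta+C\e$.

In general, divide a minimizing geodesic from $\Phi(x)$ to $\Phi(x')$ into $63$
equal arcs, each of length less than $1/20$. Choose preimages under $\Phi$ of the
division points, and add up the resulting $63$ inequalities.\qed

\section{Proof of Theorems~\ref{A} and~\ref{B}}\label{s5}

In the next two lemmas we take $\e=\lambda_{n+1}-n$, and assume
$0<\e\leq\e(n)$.

\step{The volume and the radius control $\lambda_{n+1}$.}
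The use of the functions $\cos d(p,\cdot)$ is classical. The bound on their
mean in terms of the radius follows \cite{Pe,Ber}.

\begin{lemma}\label{converse}
$\e\leq C(\Vol\sn-\Vol M)$ and $\e\leq C(\pi-\Rad M)$.
\end{lemma}

\begin{proof}
Choose $p$ with $\Phi(p)=e_{n+1}$, and let $c=\cos d(p,\cdot)$. By
Lemma~\ref{lip} and Proposition~\ref{distortion}, $|c-f_{n+1}|\leq C\e$. Hence
$\fint cf_{n+1}\geq\frac1{2(n+1)}$. By Laplacian comparison, the distribution
$\nu=\Delta c+nc$ is a nonnegative measure. Its mass is $n\int_Mc$. So
\[
\e\int_Mcf_{n+1}=-\int_Mf_{n+1}\,d\nu\leq C\int_Mc,
\]
and therefore $\e\leq C\fint c$.

Let $v(t)$ be the fraction of the volume of $M$ lying within distance $t$ of $p$.
Let $v_0(t)$ be the same quantity for $\sn$, extended by $1$ for $t\geq\pi$. Then
\[
\fint c=\int_0^\pi\bigl(v(t)-v_0(t)\bigr)\sin t\,dt .
\]
Bishop's inequality $v\leq v_0\Vol\sn/\Vol M$ gives the first assertion.

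For the second, put $\eta=\pi-\Rad M$, and choose $p'$ with
$d(p,p')\geq\pi-\eta$. For $t<\pi-\eta$, the open balls with centres $p,p'$ and
radii $t$ and $\pi-\eta-t$ are disjoint. The Bishop--Gromov inequality at $p'$
gives $v(t)\leq1-v_0(\pi-\eta-t)=v_0(t+\eta)$. The bound $v(t)\leq v_0(t+\eta)$ is
trivial for larger $t$. Hence $v-v_0\leq C\eta$.
\end{proof}

\step{$\lambda_n$ controls the volume.}

\begin{lemma}\label{volume}
$\Vol\sn-\Vol M\leq C(\lambda_n-n)+C\e^{3/2}$.
\end{lemma}

\begin{proof}
Let $F'=(f_1,\dots,f_n)$ and $a=a_n$. Lemma~\ref{gram} says that
$(\langle\nabla f_i,\nabla f_j\rangle)_{i,j\leq n}\leq a^2I-F'\otimes F'$. Taking
determinants, we get
\[
\Jac F'\leq a^{n-1}\sqrt{a^2-|F'|^2},
\]
where $\Jac$ is the absolute value of the Jacobian.

Let $s=\min|F|$, so that $1-C\e\leq s\leq1$. For $y\in\R^n$ with $|y|<s$, the map
$(F-(y,0))/|F-(y,0)|$ is homotopic to $\Phi$. It is therefore onto, and takes
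both values $\pm e_{n+1}$. So $y$ has at least two preimages under $F'$. By the
area formula,
\begin{align*}
a^{n-1}\Bigl(a^2-\frac n{n+1}\Bigr)\Vol M
&=a^{n-1}\int_M\bigl(a^2-|F'|^2\bigr)\geq\int_M\sqrt{a^2-|F'|^2}\;\Jac F'\\
&\geq2\int_{|y|<s}\sqrt{1-|y|^2}\,dy\geq\frac{\Vol\sn}{n+1}-C\e^{3/2}.
\end{align*}
The lemma follows, since $a^2\leq1+C(\lambda_n-n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\e=\lambda_{n+1}-n$. If $\e=0$, then $M=\sn$ by Obata's theorem, and there is
nothing to prove. If $\e>\e(n)$, then Theorem~\ref{known} bounds all five
deficits from below by a positive constant depending only on $n$. They are also
bounded from above by such a constant, so they are comparable.

Suppose that $0<\e\leq\e(n)$. Since $\Phi$ is onto,
Proposition~\ref{distortion} gives $d_{GH}(M,\sn)\leq C\e$. The radius is
$2$-Lipschitz with respect to $d_{GH}$. By Lemma~\ref{converse},
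\[
\e\leq C(\pi-\Rad M)\leq C\,d_{GH}(M,\sn)\leq C\e .
\]
By Lemmas~\ref{converse} and~\ref{volume},
\[
\e\leq C(\Vol\sn-\Vol M)\leq C(\lambda_n-n)+C\e^{3/2}\leq C\e .
\]
For $\e(n)$ small, the term $C\e^{3/2}$ can be absorbed, and we get
$\e\leq C(\lambda_n-n)$. Since $\lambda_n-n\leq\e$, all five deficits are
comparable to $\e$.

The last part of the theorem now follows from Theorem~\ref{known} and
Propositions~\ref{aubry}(i) and~\ref{distortion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The universal cover $\widetilde M$ has volume $(1-\eta)\Vol\sn$. By
Theorem~\ref{A}, $\lambda_{n+1}(\widetilde M)\leq n+C\eta$, and the map $\Phi$ of
$\widetilde M$ is onto and distorts distances by at most $C\eta$. By
Proposition~\ref{aubry}(ii), it is equivariant for a free orthogonal action of
$\pi_1(M)$. In both quotients, distances are minima over the group of distances
upstairs. So the induced surjection $M\to\sn/\pi_1(M)$ also distorts distances by
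at most $C\eta$.
\end{proof}

\section{Optimality of the number of eigenvalues}\label{s6}

We prove Theorem~\ref{C}. Let $n\geq4$. Our metrics are modifications of the
Riemannian Schwarzschild--de Sitter metrics of Kottler and Tangherlini
\cite{Ko,Ta}. We take a small mass and add a term that removes the conical
singularity. Geometrically, this amounts to a surgery on a short circle in the
collapsing examples of \cite[\S7]{Au}. Doubly warped products were used to produce
topology in positive Ricci curvature in \cite{Ot,SY}.

\medskip
\noindent{\bf Example.} Given $0<\eta<1/4$, put $c=1-\eta$. For $\sigma>0$ and a
real number $k\geq2$, consider
\[
W(s)=1-s^2-(\sigma/s)^{n-3}-(s/c)^k,\qquad s>0 .
\]
This function is strictly concave, and negative at $s=\sigma$ and at $s=c$.

\step{Choice of the parameters.}
Fix $k_0\geq2$ such that $1-s^2-(s/c)^{k_0}>0$ at $s=1-2\eta$. Then take
$\sigma<\eta/2$ so small that $1-c^2-(\sigma/c)^{n-3}>0$, and that
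$W(2\sigma)>0$ and $W(1-2\eta)>0$ for $k=k_0$. The last two inequalities then hold
for all $k\geq k_0$. So $W$ has exactly two zeros, which are simple, depend
continuously on $k$, and satisfy
\[
\sigma<s_-<2\sigma,\qquad 1-2\eta<s_+<c .
\]
We have
\[
W'(s)=-2s+\frac{n-3}s\Bigl(\frac\sigma s\Bigr)^{n-3}-\frac ks\Bigl(\frac sc\Bigr)^k .
\]
For $k=k_0$, we get $|W'(s_+)|\leq2+k_0/c$, while $W'(s_-)\to\infty$ as
$\sigma\to0$. We fix $\sigma$ so that $W'(s_-)>|W'(s_+)|$ for $k=k_0$.

Now let $k\to\infty$. Then $W'(s_-)\leq(n-3)/\sigma$ stays bounded. On the other
hand $s_+\to c$, so that
\[
(s_+/c)^k\to1-c^2-(\sigma/c)^{n-3}>0,
\]
and $|W'(s_+)|\to\infty$. By continuity, there is $k>k_0$ for which
\[
W'(s_-)=-W'(s_+)=:2\kappa>0 .
\]

\step{The metric.}
On $(s_-,s_+)\times(\R/2\pi\mathbb Z)\times\Sp^{n-2}$, set
\[
g_\eta=\frac{ds^2}{W}+\frac{W}{\kappa^2}\,d\theta^2+s^2g_{\Sp^{n-2}} .
\]
Let $t$ be the arc length in the $s$ direction, so that $\dot s=\sqrt W$. Then
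$g_\eta=dt^2+b^2d\theta^2+s^2g_{\Sp^{n-2}}$, with $b=\dot s/\kappa$. The function
$s(t)$ solves $\ddot s=W'(s)/2$, and $\dot s$ vanishes at both ends of the
interval. So $s$ extends smoothly and evenly across each end, while $b$ extends
oddly, with $\dot b=\pm1$ at the ends. Hence $g_\eta$ extends to a smooth metric
on $\Sp^2\times\Sp^{n-2}$.

\step{The Ricci curvature.}
By the formulas for doubly warped products, the Ricci tensor has the eigenvalues
\[
-\frac{W''}2-\frac{(n-2)W'}{2s}\quad\text{along }\Sp^2,\qquad
-\frac{W'}s+\frac{(n-3)(1-W)}{s^2}\quad\text{along }\Sp^{n-2}.
\]
Both expressions are linear in $1-W$. A term $s^j$ of $1-W$ contributes
$\frac j2(j+n-3)s^{j-2}$ to the first and $(j+n-3)s^{j-2}$ to the second. These
contributions equal $n-1$ for $j=2$, vanish for $j=3-n$, and are positive for
$j=k$. Thus $\Ric_{g_\eta}\geq n-1$.

\step{The spectrum.}
Let $\varphi$ be the restriction to $\Sp^{n-2}$ of a linear form on $\R^{n-1}$.
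The functions $s\varphi$ have mean zero and form a space of dimension $n-1$. The
volume element is $\kappa^{-1}s^{n-2}\,ds\,d\theta\,d\mathrm{vol}_{\Sp^{n-2}}$, and
$|\nabla(s\varphi)|^2=W\varphi^2+|\nabla^{\Sp^{n-2}}\varphi|^2$. Since
$W\leq1-s^2$, the min-max principle gives
\[
\lambda_{n-1}(g_\eta)\leq
\frac{\int_{s_-}^{s_+}(W+n-2)\,s^{n-2}\,ds}{\int_{s_-}^{s_+}s^n\,ds}
\leq(n-1)\,\frac{\int_{s_-}^{s_+}s^{n-2}\,ds}{\int_{s_-}^{s_+}s^n\,ds}-1 .
\]
As $\eta\to0$, we have $s_-\to0$ and $s_+\to1$, so the right-hand side tends to
$(n+1)-1=n$.

Finally, $\Sp^2\times\Sp^{n-2}$ is not homotopy equivalent to $\sn$. So no
index smaller than $n$ forces the homotopy type of the sphere, whereas the index
$n$ does, by Theorem~\ref{known}. This proves Theorem~\ref{C}.\qed

\end{document}
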